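\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Av}{\mathop{\mathbb{E}}}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sh}{\mathord}{mcy}{"58}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{converse}{Converse Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\begin{document}
\title[$3$-Selmer groups and del Pezzo surfaces]{$3$-Selmer groups, polynomial values and del Pezzo surfaces of degree one}
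\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E_k$ be the Mordell curve $y^2=x^3+k$ and let $P\in\Z[t]$ be any non-constant polynomial. We prove that for $100\%$ of the integers $B$, the family $E_{P(t)+B}$ contains many curves of $3$-Selmer rank $0$ and many of $3$-Selmer rank $1$. We apply this, together with the rank one $3$-converse theorem announced by OpenAI, to the del Pezzo surfaces $y^2=x^3+Az^6+Bw^6$ of degree one. Their rational points are Zariski dense, and dense in the real locus, for $100\%$ of the pairs $(A,B)$, and also for $100\%$ of the integers $B$ when $A\neq0$ is fixed. The same holds in a larger family of isotrivial del Pezzo surfaces.
\end{abstract}

\maketitle

\section*{Introduction}

The curve $E_k:y^2=x^3+k$ has a rational $3$-isogeny, whose Selmer group is closely tied to the $3$-torsion in the class groups of $\Q(\sqrt k)$ and $\Q(\sqrt{-3k})$. Jha, Majumdar and Shingavekar \cite{JMS} make this relation precise through upper and lower bounds, and they deduce that each of the $3$-Selmer ranks $0$ and $1$ occurs for a positive proportion of $k$ in explicit congruence classes. Bhargava, Elkies and Shnidman \cite{BES} compute the average size of the isogeny Selmer group under general congruence conditions, and Kriz and Li \cite{KL} obtain positive proportions for the analytic ranks $0$ and $1$.

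These counting results concern sets of $k$ of positive density. Questions about surfaces require $k$ to run over the values of a polynomial $F$, and such values have density zero once $\deg F\ge2$. The case of degree six is of particular interest. If $F$ is a separable sextic, then
\[
S_F:\quad y^2=x^3+F(t)
\]
is an affine chart of a del Pezzo surface of degree one. Every such surface is expected to have Zariski dense rational points. This is open even for the diagonal surfaces $y^2=x^3+Az^6+Bw^6$, which correspond to $F=At^6+B$.

Koll\'ar and Mella \cite{KM} settle the del Pezzo surfaces of degree one that carry a conic bundle, so the main difficulty lies in Picard rank one. Salgado and van Luijk \cite{SvL} give a criterion for density which asks for a suitable rational point; see also \cite{CLOP} for recent work on unirationality. For diagonal surfaces with $3AB$ not a square, V\'arilly-Alvarado \cite{VA} finds infinitely many fibres of root number $-1$. He obtains density by assuming that $\Sh$ is finite for all curves of $j$-invariant $0$ (see \cite{DN} for further cases). Desjardins and Winter \cite{DW} prove that on a diagonal surface a single fibre of positive rank, with $t\ne0,\infty$, implies density. By testing one fixed fibre, their criterion reaches a positive proportion of the surfaces. It cannot be expected to reach more than half of them in this way.

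We prove density for $100\%$ of the diagonal surfaces. To pass from Selmer groups to points we use the following recent result.

\begin{converse}[announced in {\cite[Theorem 1.1]{OA}}; see also \cite{BT}]
If $E/\Q$ is an elliptic curve and $\Sel^{3^\infty}(E/\Q)$ has $\Z_3$-corank one, then $E(\Q)$ has rank one.
\end{converse}

Since \cite{OA} is a preprint, we mention this theorem in every statement that depends on it. It has been applied to other surfaces in \cite{CS}. It does not remove the hypothesis in \cite{VA}, because a root number gives only the parity of the Selmer corank, and one needs a fibre where the corank is exactly one.

\begin{theorem}[Theorem \ref{main}]\label{intromain}
Let $P\in\Z[t]$ be of the form $g(f(t))$, where $g\in\Q[t]$ is quadratic and $f\in\Q[t]$ is cubic; for example $P=t^6$. Grant the Converse Theorem. Then the surface
\[
y^2=x^3+AP(t)+B
\]
has Zariski dense rational points, and these are dense in its real locus,
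\begin{enumerate}
\item for $100\%$ of the integers $B$, for every fixed integer $A\neq0$;
\item for $100\%$ of the pairs $(A,B)\in\Z^2$, ordered by $\max(|A|,|B|)$.
\end{enumerate}
In both cases, $100\%$ of the associated del Pezzo surfaces have Picard rank one over $\Q$.
\end{theorem}

The main step is a result on Selmer groups. It is unconditional and holds for polynomials of every degree. For $r\in\{0,1\}$, let $\G_r$ be the set of non-zero integers $k$ such that $E_k(\Q)[3]=0$ and $\dim_{\F_3}\Sel^3(E_k/\Q)=r$.

\begin{theorem}[Theorem \ref{selmer}]\label{introselmer}
Let $P\in\Z[t]$ have degree $d\geq1$, let $r\in\{0,1\}$ and let $\varepsilon>0$. There is a $\gamma>0$ with the following property. For $X$ large and for all but $\varepsilon X$ integers $|B|\le X$, we have $P(t)+B\in\G_r$ for at least $\gamma X^{1/d}$ positive integers $t\le 4X^{1/d}$.
\end{theorem}

The proof has two parts. An isogeny descent can detect Selmer rank $r$ only when a certain product of local factors is close to $1$, and the coefficients of the polynomial may push this product far away from $1$. We correct it by making $P(t)+B$ divisible by the squares of a few primes $q\equiv2\pmod3$. Then \cite{BES} shows that $\G_r$ is dense in every suitable long progression. In the second part we transfer this lower bound from progressions to the values of $P+B$, by a mean square estimate in $B$. The estimate is applied to the indicator function of $\G_r$, which is bounded, so no second moment of Selmer groups or class groups is needed.

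The transfer follows the method by which Davenport and Heilbronn \cite{DH} showed that almost all integers are the sum of a prime and a $d$-th power. Averaging over the coefficients of a variety in order to find rational points is also the theme of \cite{SkS,BLS,BZ}. The geometric step, from one fibre to the whole surface, uses the trisections of \cite{DW}, which Nijgh \cite{Ni} extended to a general cubic $f$. We claim no novelty for that construction, but we include a short proof of the form we need.

Theorem \ref{intromain} falls short of density for every diagonal surface. Remark \ref{limits} explains why the method cannot reach that statement.

In \S\ref{setup} we collect the facts about the $3$-isogeny that we use, and \S\ref{additive} contains two mean square estimates. The local theory and the proof of Theorem \ref{introselmer} are in \S\ref{selmersec}. The application to del Pezzo surfaces is in \S\ref{applications}.

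\section{The set-up}\label{setup}

\noindent{\bf Notation.}
\begin{itemize}
\item $\Av_{t\in I}$ is the average over a finite set $I$. We write $e(\theta)=e^{2\pi i\theta}$, and $\|\theta\|$ is the distance from $\theta$ to $\Z$.
\item A property holds for $100\%$ of the integers $B$ if it fails for $o(X)$ of those with $|B|\le X$. For pairs with $|A|,|B|\le X$ we allow $o(X^2)$ exceptions.
\item Throughout \S\ref{additive} and \S\ref{selmersec}, $P\in\Z[t]$ is a fixed polynomial of degree $d\ge1$ with leading coefficient $\lambda$, and $r\in\{0,1\}$ is fixed. The letter $\sigma$ denotes a sign $\pm1$.
\end{itemize}

Let $\phi:E_k\to E_{-27k}$ be the $3$-isogeny with kernel $\{O,(0,\pm\sqrt k)\}$. Its dual $\widehat\phi$ has kernel $\{O,(0,\pm\sqrt{-27k})\}$. For a place $v$ of $\Q$ and $k\in\Q_v^*$, put
\[
c_v(k)=\frac{|E_{-27k}(\Q_v)/\phi(E_k(\Q_v))|}{|E_k(\Q_v)[\phi]|}.
\]
This is an integral power of $3$, and it depends only on the class of $k$ in the finite group $\Q_v^*/\Q_v^{*6}$. For $k\in\Q^*$, almost all of these factors are $1$ and we set $c(k)=\prod_vc_v(k)$. The formula of Cassels \cite{Ca} reads
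\begin{equation}\label{cassels}
\frac{|\Sel^\phi(E_k/\Q)|}{|\Sel^{\widehat\phi}(E_{-27k}/\Q)|}
=\frac{|E_k(\Q)[\phi]|}{|E_{-27k}(\Q)[\widehat\phi]|}\,c(k).
\end{equation}

\begin{lemma}\label{descent}
\begin{enumerate}
\item Let $k$ be an integer such that neither $k$ nor $-3k$ is a square. If $c(k)=3^{-r}$ with $r\in\{0,1\}$, and $\Sel^\phi(E_k/\Q)=0$, then $k\in\G_r$.
\item If $k\in\G_r$, then $\Sel^{3^\infty}(E_k/\Q)$ has corank $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Neither kernel has a non-trivial rational point, so $E_k(\Q)[3]=0$. By \eqref{cassels}, the group $\Sel^{\widehat\phi}(E_{-27k}/\Q)$ has dimension $r$. The exact sequence of \cite[Lemma 6.1]{SS} becomes
\[
0\to\Sel^3(E_k/\Q)\to\Sel^{\widehat\phi}(E_{-27k}/\Q)\to
\frac{\Sh(E_{-27k}/\Q)[\widehat\phi]}{\phi(\Sh(E_k/\Q)[3])}\to0 .
\]
The last term has even dimension by the Cassels--Tate pairing \cite[Prop.~49]{BES}. As $r\le1$, it vanishes.

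(2) Since $E_k(\Q)[3]=0$, the group $\Sel^3(E_k/\Q)$ is the $3$-torsion of $\Sel^{3^\infty}(E_k/\Q)$. The quotient of the latter by its maximal divisible subgroup carries a non-degenerate alternating pairing. Hence $r$ exceeds the corank by a non-negative even number, which must be $0$.
\end{proof}

The following special case of the theorem of Bhargava, Elkies and Shnidman is our only input from the counting of binary cubic forms.

\begin{theorem}[{\cite[Theorem 2]{BES}}]\label{bes}
Let $W\ge1$ and $\kappa$ be integers, and let
\[
\mathcal S=\{k\in\Z:\ \sigma k>0,\ \ k\equiv\kappa\!\!\pmod W,\ \ p^2\nmid k\text{ for all primes }p\nmid W\}.
\]
Let $\bar c_p$ be the mean value of $c_p$ on the closure of $\mathcal S$ in $\Z_p$. When $\mathcal S$ is ordered by $|k|$, the average of $|\Sel^\phi(E_k/\Q)|$ over $\mathcal S$ exists and equals $1+c_\infty(\sigma)\prod_p\bar c_p$. \qed
\end{theorem}

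\section{Some additive number theory}\label{additive}

Given a sign $\sigma$, a positive integer $W$ and real numbers $\eta,X>0$ with $\eta X\ge1$, put $J=\lfloor\eta X\rfloor$. For a function $h:\Z\to[0,1]$, define
\begin{equation}\label{flat}
h^\flat(k)=\Av_{0\le j<J}h(k+\sigma Wj).
\end{equation}
We show that $h$ and $h^\flat$ have nearly the same average along most polynomials in each of our two families. In both lemmas the constants, and the meaning of ``large $X$'', are independent of $h$.

We use Weyl's inequality in the following form (see \cite[Prop.~4.3]{GT}). For every $\delta>0$ there is an integer $C=C(d,\delta)$ such that, for all $N\ge1$ and all real $\theta_0,\dots,\theta_d$,
\begin{equation}\label{weyl}
\Big|\Av_{1\le j\le N}e(\theta_dj^d+\dots+\theta_0)\Big|\ge\delta
\quad\Longrightarrow\quad
\|q\theta_d\|\le CN^{-d}\ \text{ for some integer }1\le q\le C.
\end{equation}

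\begin{lemma}\label{one}
Fix integers $M\ge1$ and $t_0$, and let $I$ be the set of integers $t\equiv t_0\pmod M$ with $2X^{1/d}<t\le4X^{1/d}$. For every $\delta>0$ there is a positive integer $W_0$ with the following property. For each positive multiple $W$ of $W_0$ there is an $\eta>0$ such that, for large $X$ and every $h:\Z\to[0,1]$,
\[
\sum_{|B|\le X}\Big|\Av_{t\in I}(h-h^\flat)(P(t)+B)\Big|^2\le\delta X.
\]
\end{lemma}

\begin{proof}
We shall take $\eta\le1/W$. The sum then involves only the values of $h$ on $[-KX,KX]$, where $K\geq1$ depends only on $P$. So we may assume that $h$ vanishes outside this interval, and then $\sum_kh(k)^2\le3KX$. Put
\[
\widehat h(\theta)=\sum_kh(k)e(-k\theta),\qquad
\nu(\theta)=\Av_{t\in I}e(\theta P(t)),\qquad
\mu(\theta)=\Av_{0\le j<J}e(\sigma Wj\theta).
\]
After extending the sum to all $B\in\Z$, Parseval's identity bounds it by
\begin{equation}\label{parseval}
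\int_0^1|\widehat h(\theta)|^2\,|\nu(\theta)|^2\,|1-\mu(\theta)|^2\,d\theta
\le 3KX\sup_\theta|\nu(\theta)(1-\mu(\theta))|^2 .
\end{equation}
Choose $\delta_1>0$ with $12K\delta_1^2\le\delta$. Let $C=C(d,\delta_1)$ and $W_0=C!\,|\lambda|M^d$.

If $|\nu(\theta)|<\delta_1$, then $|\nu(\theta)(1-\mu(\theta))|\le2\delta_1$. Suppose instead that $|\nu(\theta)|\ge\delta_1$. The set $I$ is a progression of difference $M$, and for large $X$ it has at least $X^{1/d}/M$ terms. By \eqref{weyl}, $\|q\lambda M^d\theta\|\le CM^d/X$ for some $q\le C$. Since $q\lambda M^d$ divides $W$, we get $\|W\theta\|\le WCM^d/X$. Hence
\[
|1-\mu(\theta)|\le2\pi J\|W\theta\|\le2\pi\eta WCM^d\le2\delta_1
\]
once $\eta$ is small enough. Thus \eqref{parseval} is at most $12K\delta_1^2X\le\delta X$.
\end{proof}

When $A$ varies as well, finitely many values of $t$ suffice.

\begin{lemma}\label{two}
Let $\delta>0$, and let $I$ be a finite set of at least $10/\delta$ integers on which $P$ is injective. There is a positive integer $W_0$ with the following property. For each positive multiple $W$ of $W_0$ there is an $\eta>0$ such that, for large $X$ and every $h:\Z\to[0,1]$,
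\[
\sum_{|A|,|B|\le X}\Big|\Av_{t\in I}(h-h^\flat)(AP(t)+B)\Big|^2\le\delta X^2.
\]
\end{lemma}

\begin{proof}
Let $W_0$ be a common multiple of the differences $P(t')-P(t)$, for distinct $t,t'\in I$. Put $H=h-h^\flat$, so that $|H|\le1$, and expand the square. The terms with $t=t'$ contribute at most $(2X+1)^2/|I|\le\delta X^2/2$.

Now fix $t\ne t'$ and put $\Delta=P(t')-P(t)$. If we fix the value $k=AP(t)+B$, then $A$ runs over an interval of integers. So $AP(t')+B=k+A\Delta$ runs over a finite progression $\Pi_k$ of difference $\Delta$. For $0\le j<J$, translation by $\sigma Wj$ moves $\Pi_k$ by at most $WJ$ steps, because $\Delta\mid W$. This changes the sum of $h$ over $\Pi_k$ by at most $WJ$. Therefore $|\sum_{n\in\Pi_k}H(n)|\le WJ$, and
\[
\Big|\sum_{|A|,|B|\le X}H(AP(t)+B)\,H(AP(t')+B)\Big|
\le\big(2(|P(t)|+1)X+1\big)\,W\eta X .
\]
For $\eta$ small enough, this is at most $\delta X^2/2$ for all $t\neq t'$ in $I$.
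\end{proof}

\section{$3$-Selmer groups along a polynomial}\label{selmersec}

\subsection{Local theory}

\begin{lemma}\label{local}
Let $p\ge5$ be a prime and let $k\in\Z_p$.
\begin{enumerate}
\item If $v_p(k)\le1$, then $c_p(k)=1$.
\item Suppose that $p\equiv2\pmod3$ and $v_p(k)=2$. Then $c_p(k)=1/3$ if $k\in\Q_p^{*2}$, and $c_p(k)=3$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
As $p\ne3$, the factor $c_p(k)$ is the Tamagawa number of $E_{-27k}$ divided by that of $E_k$ \cite[Lemma 3.8]{Sc}. In case (1), both curves have good reduction or both have type II, and both Tamagawa numbers are $1$. In case (2), both curves have type IV. By Tate's algorithm, the Tamagawa number of $E_k$ is then $3$ if $k\in\Q_p^{*2}$ and $1$ otherwise. Since $-3\notin\Q_p^{*2}$, exactly one of $k$ and $-27k$ is a square.
\end{proof}

\begin{defn}\label{adm}
Let $M$ be a positive multiple of $6$. A class $\kappa$ modulo $M$ is \emph{$\sigma$-admissible} if, for each $p\mid M$, the set $\kappa+M\Z_p$ does not contain $0$ and $c_p$ is constant on it, and moreover
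\[
c_\infty(\sigma)\prod_{p\mid M}c_p(\kappa)=3^{-r}.
\]
\end{defn}

The next proposition says that almost every polynomial $aP+b$ takes a value in an admissible class.

\begin{proposition}\label{tuning}
Let $\varepsilon>0$. There are a positive integer $M$, divisible by $6$ and by every prime up to $3/\varepsilon$, and a set $\mathcal B\subset(\Z/M\Z)^2$ with the following properties.
\begin{enumerate}
\item The set $\mathcal B$ contains a proportion at least $1-\varepsilon$ of all pairs $(a,b)$, and a proportion at least $1-\varepsilon$ of the pairs $(1,b)$.
\item For each $(a,b)\in\mathcal B$ and each sign $\sigma$, there is an integer $t_0$ such that $aP(t_0)+b$ is $\sigma$-admissible modulo $M$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix an integer $Q_0>\max(3/\varepsilon,\,2d,\,|\lambda|,\,3)$. Each $c_v$ takes finitely many values. So there is an integer $m$ such that every product of values of $c_\infty$ and of the $c_p$ with $p\le Q_0$, one value for each place, equals $3^i$ with $|i|\le m$.

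Call a prime $q>Q_0$ \emph{useful} for $(a,b)$ if $q\equiv2\pmod3$, $q\nmid a$, and $aP+b$ has a simple root modulo $q$. The derivative $P'$ is non-zero at no fewer than $q-d+1$ points of $\F_q$, and $P$ takes at least $(q-d+1)/d$ values on these points. Hence a given prime $q>Q_0$ with $q\equiv2\pmod3$ is useful with probability at least
\[
\Big(1-\frac1q\Big)\frac{q-d+1}{dq}\ge\frac1{2d}.
\]
This holds whether $(a,b)$ or $(1,b)$ is chosen uniformly at random. For distinct $q$, these events are independent.

Let $M=\prod_{p\le Q}p^\ell$, where $Q>Q_0$ and $\ell\ge3$. Let $\mathcal B$ consist of the pairs such that
\begin{enumerate}
\item[(a)] $v_p(aP(0)+b)\le\ell-3$ for every $p\le Q_0$;
\item[(b)] no prime in $(Q_0,Q]$ divides both $a$ and $b$;
\item[(c)] at least $m+1$ primes in $(Q_0,Q]$ are useful.
\end{enumerate}
Condition (b) fails with probability at most $1/Q_0<\varepsilon/3$. Conditions (a) and (c) each fail with probability at most $\varepsilon/3$ if $\ell$ and $Q$ are large. This proves (1).

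For (2), we choose $t_0$ modulo $p^\ell$ for each $p\le Q$. If $p\le Q_0$, take $t_0\equiv0$. Since $1+p^3\Z_p\subset\Q_p^{*6}$, condition (a) shows that $aP(t_0)+b+p^\ell\Z_p$ lies in one class of $\Q_p^*/\Q_p^{*6}$. So $c_p$ is constant on it. These constants and $c_\infty(\sigma)$ have product $3^i$ with $|i|\le m$.

Next select $|i+r|$ useful primes in $(Q_0,Q]$, which is possible by (c). For each selected $q$, Hensel's lemma shows that $aP+b$ maps the residue disc of a simple root onto $q\Z_q$. So we can arrange $aP(t_0)+b\equiv q^2u\pmod{q^\ell}$ for any unit $u$. We take $u$ to be a square if $i+r>0$ and a non-square if $i+r<0$. By Lemma \ref{local}(2), the selected primes together contribute $3^{-i-r}$.

For each remaining prime $p$ in $(Q_0,Q]$, the polynomial $aP+b$ is non-zero modulo $p$ by (b), and its degree is less than $p$. Choose $t_0$ which is not a root. Then $c_p=1$ by Lemma \ref{local}(1), and the total product is $3^{-r}$.
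\end{proof}

\subsection{Selmer groups in progressions}
Let $h_r$ be the indicator function of $\G_r$.

\begin{proposition}\label{prog}
Fix a positive multiple $W$ of $6$, a sign $\sigma$ and numbers $K,\eta>0$, and define $h_r^\flat$ by \eqref{flat}. If $X$ is large, then $h_r^\flat(k)\ge1/3$ for every integer $k$ such that $0<\sigma k\le KX$ and the class of $k$ modulo $W$ is $\sigma$-admissible.
\end{proposition}

\begin{proof}
There are finitely many classes, so we fix an admissible class $\kappa$. Let $\mathcal S$ be the set in Theorem \ref{bes}. By admissibility and Lemma \ref{local}(1), each $c_v$ is constant on $\mathcal S$, and $c(n)=3^{-r}$ for all $n\in\mathcal S$. Put $\rho=\prod_{p\nmid W}(1-p^{-2})$, so that $\rho\ge9/\pi^2$. The square-free sieve and Theorem \ref{bes} give
\[
\sum_{n\in\mathcal S,\ |n|<T}1=\frac{\rho T}{W}+o(X),\qquad
\sum_{n\in\mathcal S,\ |n|<T}\big(|\Sel^\phi(E_n/\Q)|-1\big)=3^{-r}\frac{\rho T}{W}+o(X),
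\]
uniformly for $0\le T\le(K+W\eta)X$.

Take the difference of these formulae at $T=|k|+WJ$ and $T=|k|$. The first shows that $\rho J+o(X)$ of the integers $n=k+\sigma Wj$, $0\le j<J$, lie in $\mathcal S$. A non-trivial Selmer group contributes at least $2$ to the second sum, so $\Sel^\phi(E_n/\Q)\ne0$ for at most $\rho J/2+o(X)$ of them. Only $O(X^{1/2})$ of them have $n$ or $-3n$ a square. The rest lie in $\G_r$, by Lemma \ref{descent}(1). Thus $h_r^\flat(k)\ge\rho/2-o(1)$, and $\rho/2>1/3$.
\end{proof}

\subsection{Selmer groups at polynomial values}

\begin{theorem}\label{selmer}
Let $P\in\Z[t]$ have degree $d\ge1$ and let $r\in\{0,1\}$.
\begin{enumerate}
\item For every $\varepsilon>0$ there is a $\gamma>0$ such that, for large $X$ and all but $\varepsilon X$ integers $|B|\le X$, there are at least $\gamma X^{1/d}$ positive integers $t\le4X^{1/d}$ with $P(t)+B\in\G_r$.
\item For every $n\geq1$ and for $100\%$ of the pairs $(A,B)$, there are at least $n$ positive integers $t$ with $AP(t)+B\in\G_r$.
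\end{enumerate}
\end{theorem}

\begin{proof}
Let $0<\varepsilon<1/4$ and take $M$ and $\mathcal B$ from Proposition \ref{tuning}. It is enough to bound the proportion of exceptions by $5\varepsilon+o(1)$. We treat both parts together, with $A=1$ in part (1).

Discard the pairs $(A,B)$ whose class is not in $\mathcal B$. In part (2), discard also those with $|A|<\varepsilon X$. This removes a proportion at most $2\varepsilon+o(1)$. Divide the remaining pairs according to their class $(a,b)$ modulo $M$ and the sign of $A$, and let $\Omega$ be one of the finitely many parts. Let $\sigma$ be the sign of $\lambda A$ on $\Omega$, and choose $t_0$ such that $aP(t_0)+b$ is $\sigma$-admissible modulo $M$.

In part (1), let $I$ be as in Lemma \ref{one} and put $\delta=\varepsilon/(144M)$. For large $X$ we have $|\Omega|\ge X/M$, and $\sigma P(t)>X$ for all $t\in I$.

In part (2), put $\delta=\varepsilon/(144M^2)$. For large $X$ we have $|\Omega|\ge X^2/M^2$. Let $I$ be a fixed finite set of at least $\max(12n,10/\delta)$ positive integers $t\equiv t_0\pmod M$. We take them so large that the values $P(t)$ are distinct, have the sign of $\lambda$, and exceed $1/\varepsilon$ in absolute value.

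In either case there is a constant $K$ such that
\[
0<\sigma(AP(t)+B)\le KX\qquad\text{for all }(A,B)\in\Omega,\ t\in I .
\]
Take $W_0$ from Lemma \ref{one} or Lemma \ref{two}, put $W=(MW_0)^2$, and take the corresponding $\eta$. Define
\[
R(A,B)=\Av_{t\in I}h_r(AP(t)+B),\qquad R^\flat(A,B)=\Av_{t\in I}h_r^\flat(AP(t)+B).
\]
The lemma gives $\sum_\Omega|R-R^\flat|^2\le\varepsilon|\Omega|/144$. Hence
\begin{equation}\label{close}
|R-R^\flat|\le1/12\quad\text{for all but }\varepsilon|\Omega|\text{ pairs in }\Omega .
\end{equation}

It remains to bound $R^\flat$ from below. Let $\mathcal P$ be the finite set of primes that divide $W$ but not $M$. Each $p\in\mathcal P$ exceeds $3/\varepsilon$ and satisfies $p^2\mid W$. Suppose that $k=AP(t)+B$ is not divisible by $p^2$ for any $p\in\mathcal P$. Then Lemma \ref{local}(1) shows that $k$ is $\sigma$-admissible modulo $W$, and Proposition \ref{prog} gives $h_r^\flat(k)\ge1/3$.

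For fixed $A$ and $t$, this condition on $k$ fails for a proportion at most $\sum_{p\in\mathcal P}p^{-2}+o(1)\le\varepsilon$ of the relevant $B$, uniformly in $A$ and $t$. By Markov's inequality, for all but $2\varepsilon|\Omega|$ pairs it holds for at least half of the $t\in I$. For these pairs $R^\flat\ge1/6$.

Together with \eqref{close}, this shows that $R\ge1/12$ for all but $3\varepsilon|\Omega|$ pairs in $\Omega$. For such a pair, at least $|I|/12$ elements $t\in I$ have $AP(t)+B\in\G_r$. This number is at least $X^{1/d}/(12M)$ in part (1), and at least $n$ in part (2).
\end{proof}

\section{Applications}\label{applications}

For $F\in\Q[t]$, recall that $S_F$ is the affine surface $y^2=x^3+F(t)$. We shall use the function
\[
\Psi=F\,x\,y\,(x^3+4F)(x^3-8F)
\]
on $S_F$. On a smooth fibre, the zeros of $\Psi$ are torsion points, of order $2$, $3$ or $6$. Conversely, the classical determination of $E_k(\Q)_{\rm tors}$ shows that every affine rational torsion point of a smooth fibre is a zero of $\Psi$. So a point of $S_F(\Q)$ has infinite order on a smooth fibre if and only if $\Psi$ does not vanish at it.

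\subsection{From one fibre to the whole surface}
The curves in the following proof are those of \cite{DW} and \cite{Ni}. They are the pull-backs under $Z=f(t)$ of the tangent plane sections of the cubic surface $y^2=x^3+aZ^2+b$.

\begin{proposition}\label{spread}
Let $F=af^2+b$, where $a\in\Q^*$, $b\in\Q$ and $f\in\Q[t]$ is cubic. Suppose that some $t_0\in\Q$ satisfies $f''(t_0)\ne0$ and $k:=F(t_0)\neq0$, and that $E_k(\Q)$ is infinite. Then $S_F(\Q)$ is dense in $S_F(\R)$ and Zariski dense in $S_F$.
\end{proposition}

\begin{proof}
\emph{Step 1: a family of plane cubics.} Write $f(t_0+s)=Z_0+f_1s+f_2s^2+f_3s^3$, so that $f_2f_3\ne0$. For a point $R=(x_0,y_0)$ of $E_k$ with $y_0\ne0$, put
\[
\alpha=\frac{3x_0^2}{2y_0},\qquad\beta=\frac{aZ_0}{y_0},\qquad
\xi=(\alpha+\beta u)^2-3x_0-au^2,
\]
where $u$ is a variable. Expanding and using $y_0^2=x_0^3+aZ_0^2+b$, we find
\[
\big(y_0+(\alpha+\beta u)\xi\big)^2=(x_0+\xi)^3+a(Z_0+u\xi)^2+b .
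\]
Let $C_R$ be the projective closure of the curve $f(t_0+s)=Z_0+u\xi$ in the $(s,u)$-plane. Its equation is
\begin{equation}\label{CR}
f_1s+f_2s^2+f_3s^3=g_1u+g_2u^2+g_3u^3,
\end{equation}
where $g_1=\alpha^2-3x_0$, $g_2=2\alpha\beta$ and $g_3=\beta^2-a$. The affine part of $C_R$ maps to $S_F$ by
\[
\iota_R(s,u)=\big(x_0+\xi,\ y_0+(\alpha+\beta u)\xi,\ t_0+s\big).
\]
The point $O_R=(0,0)$ of $C_R$ maps to $-2R$ on the fibre over $t_0$. When $C_R$ is smooth, we take $O_R$ as its origin, and we let $T_R$ be the third point in which the tangent at $O_R$ meets $C_R$.

\emph{Step 2: a cubic of positive rank.} First let $R$ be the generic point of $E_k$. The function $\tau=x_0/y_0$ is a uniformizer at the origin of $E_k$, and $x_0=\tau^{-2}(1+O(\tau^6))$. In $\Q((\tau))$ we therefore have
\[
g_1=-\tfrac34\tau^{-2}+O(\tau^4),\qquad g_2=O(\tau^2),\qquad g_3=-a+O(\tau^6).
\]
Substitute $s=s'/\tau$ and $u=u'/\tau$ in \eqref{CR}, and multiply by $\tau^3$. The result has coefficients in $\Q[[\tau]]$, and its reduction is
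\[
f_3s'^3=-\tfrac34u'-au'^3 .
\]
This is a smooth projective cubic with a flex at $(0,0)$. Hence $C_R$ is smooth, it has good reduction at $\tau=0$, and $T_R$ lies in the kernel of reduction. That kernel is torsion-free, as the residue field has characteristic zero.

The tangent at $O_R$ has direction $(g_1,f_1)$. So $T_R=O_R$ would force $f_2g_1^2-g_2f_1^2=0$. This is impossible, since the left side has a pole of order four at $\tau=0$. Thus $T_R$ has infinite order over the function field of $E_k$.

It follows that for all but finitely many $R\in E_k(\Q)$, the cubic $C_R$ is smooth, $g_3\ne0$, and $nT_R\neq O_R$ for $1\le n\le12$. Fix such an $R$ which has infinite order on $E_k$. By Mazur's theorem \cite{Ma}, a rational torsion point has order at most $12$. So $C_R(\Q)$ is infinite.

\emph{Step 3: density.} The real locus of a smooth plane cubic consists of a component $\Gamma$ and possibly an oval. Counted with multiplicity, every real line meets $\Gamma$ in an odd number of points and the oval in an even number. The tangent at $O_R$ cuts out $2O_R+T_R$, so $T_R\in\Gamma$. The closure of $C_R(\Q)$ is an infinite closed subgroup of $C_R(\R)$, hence a union of components. It therefore contains $\Gamma$.

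Each real line $s=\text{const}$ meets $\Gamma$, and it does so at an affine point because $g_3\neq0$. The function $\Psi\circ\iota_R$ does not vanish at $O_R$, since $-2R$ has infinite order, so it has only finitely many zeros on $C_R$. Consequently the rational numbers $t$ for which $E_{F(t)}$ is an elliptic curve of positive rank are dense in $\R$.

For each such $t$ the group $E_{F(t)}(\R)$ is a circle, so $E_{F(t)}(\Q)$ is dense in it. The projection $(x,y,t)\mapsto(y,t)$ is a homeomorphism from $S_F(\R)$ onto $\R^2$, and we have shown that the image of $S_F(\Q)$ is dense. In particular, $S_F(\Q)$ is not contained in a finite union of curves.
\end{proof}

\subsection{Del Pezzo surfaces of degree one}
If $F$ is a separable sextic, the equation $y^2=x^3+w^6F(z/w)$ defines a del Pezzo surface $\overline S_F\subset\mathbb P(2,3,1,1)$ of degree one, which contains $S_F$ as a dense open subset. Fibres of rank zero control its Picard rank.

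\begin{lemma}\label{picard}
There is an absolute constant $n_0$ with the following property. If $F\in\Q[t]$ is a separable sextic and $F(t)\in\G_0$ for at least $n_0$ integers $t$, then $\overline S_F$ has Picard rank one over $\Q$.
\end{lemma}

\begin{proof}
Blowing up the base point of the anticanonical pencil gives a rational elliptic surface whose fibres are all irreducible. By \cite{Sh}, its group of sections over $\overline\Q$ is the root lattice of type $\mathrm E_8$, and the Picard rank of $\overline S_F$ is one more than the rank of the group of sections over $\Q$.

Suppose that the latter group is non-zero. It is the fixed lattice of a subgroup of the finite group $\mathrm{Aut}(\mathrm E_8)$, so it contains a non-zero section of absolutely bounded height. The coordinates $x(t)$ and $y(t)$ of this section have bounded degree. The section has infinite order, so $\Psi$ restricts on it to a non-zero rational function of bounded degree. If $F(t)\in\G_0$, then $E_{F(t)}(\Q)$ is finite, and so $t$ is a pole of $x$ or a zero of this function. There are only boundedly many such $t$.
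\end{proof}

\begin{theorem}\label{main}
Let $P=g\circ f\in\Z[t]$, where $g,f\in\Q[t]$ have degrees $2$ and $3$, and put $F=AP+B$. Consider either the integers $B$ with $A\ne0$ fixed, or the pairs $(A,B)\in\Z^2$. In each case, for $100\%$ of the parameters:
\begin{enumerate}
\item $\overline S_F$ is a del Pezzo surface of degree one and of Picard rank one over $\Q$;
\item granting the Converse Theorem, $\overline S_F(\Q)$ is Zariski dense in $\overline S_F$ and dense in $\overline S_F(\R)$.
\end{enumerate}
\end{theorem}

\begin{proof}
The polynomial $F$ is a separable sextic unless $A=0$ or $-B/A$ is a critical value of $P$. These parameters have density zero. When $A$ is fixed, apply Theorem \ref{selmer}(1) to the polynomial $AP$; otherwise apply Theorem \ref{selmer}(2) to $P$. For $100\%$ of the parameters we obtain at least $n_0$ integers $t$ with $F(t)\in\G_0$, and at least two with $F(t)\in\G_1$. Lemma \ref{picard} now gives (1).

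Since $f''$ has only one root, there is an integer $t_0$ with $F(t_0)\in\G_1$ and $f''(t_0)\ne0$. By Lemma \ref{descent}(2) and the Converse Theorem, $E_{F(t_0)}(\Q)$ is infinite. Completing the square in $g$ gives $F=a(f+f_0)^2+b$ with $a\in\Q^*$ and $f_0,b\in\Q$. So Proposition \ref{spread} applies. Finally, $S_F(\R)$ is dense in $\overline S_F(\R)$ because $\overline S_F$ is smooth. This proves (2).
\end{proof}

Taking $P=t^6$ and changing the signs of $x$ and $A$, we get the following.

\begin{corollary}
Grant the Converse Theorem and fix an integer $A\ne0$. For $100\%$ of the integers $n$, the rational solutions of $x^3+y^2+Az^6=n$ are dense among the real solutions. \qed
\end{corollary}

\begin{rem}\label{limits}
Some exceptional set is unavoidable in Theorem \ref{selmer}. V\'arilly-Alvarado \cite{VA} gives diagonal surfaces, with $3AB$ a square, on which every fibre has root number $+1$. By the $3$-parity theorem, no fibre of such a surface has $3^\infty$-Selmer corank one. Density for all diagonal surfaces therefore needs another source of points.

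For an arbitrary sextic $P$, Theorem \ref{selmer} and the Converse Theorem still give arbitrarily many fibres of rank one on $100\%$ of the surfaces. We do not know an analogue of Proposition \ref{spread} in that generality.
\end{rem}

\end{document}
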